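\documentclass[11pt]{article}

\usepackage[a4paper,margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Haus}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sI}{\mathsf{I}}
\newcommand{\eps}{\varepsilon}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\diag}{\operatorname{diag}}

\title{An Effective Bound for the Exceptional Set\\ of the Littlewood Conjecture}
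\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that the pairs $(\alpha,\beta)\in[0,1]^2$ with
$q\|q\alpha\|\|q\beta\|\geq\eps$ for all $1\leq q\leq Q$ can be covered by
\[
 \exp\Bigl(\eps^{-C}\exp\bigl(C(\log\log Q)^{3/4}\bigr)\Bigr)
\]
squares of side $1/Q$, where $C$ is an effective absolute constant. For
fixed $\eps$ the logarithm of this number is $(\log Q)^{o(1)}$, whereas the
theorem of Einsiedler, Katok and Lindenstrauss corresponds to $o(\log Q)$.
In particular, the exceptional set of the Littlewood conjecture has zero
Hausdorff measure for the gauge function $\exp(-(\log(1/r))^s)$ for every
$s>0$.

We give applications to the Littlewood conjecture with a logarithmic factor,
to the continued fractions of a counterexample, and to Minkowski's bound in
cubic fields. The proof uses no ergodic theory. It combines an incidence
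lemma for points and lines with the theory of systolic complexes.
\end{abstract}

\section{Introduction}

Let $\|x\|$ be the distance from a real number $x$ to the nearest integer.
Littlewood conjectured that
\begin{equation}\label{eq:lc}
 \liminf_{q\to\infty}q\|q\alpha\|\|q\beta\|=0
 \qquad\text{for all }(\alpha,\beta)\in\R^2 .
\end{equation}
Let $E$ be the set of pairs for which the lower limit is positive. For
$0<\eps\leq1/2$ and $Q\geq16$, put
\[
 E(\eps,Q)=\{(\alpha,\beta)\in[0,1]^2:
 q\|q\alpha\|\|q\beta\|\geq\eps\ \text{ for }1\leq q\leq Q\},
\]
and let $N(\eps,Q)$ be the least number of squares of side $1/Q$ that cover
this set.

Einsiedler, Katok and Lindenstrauss \cite{EKL} proved that $E$ has Hausdorff
dimension zero. More precisely, for fixed $\eps$ the set
$\bigcap_QE(\eps,Q)$ has box dimension zero. Their proof passes to a
limiting measure and classifies the measures of positive entropy that are
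invariant under the diagonal group on $\SL_3(\R)/\SL_3(\Z)$. It gives neither
a rate nor any uniformity in $\eps$. The same holds for the $p$-adic analogue
due to Einsiedler and Kleinbock \cite{EKl}. Usuki \cite{Usuki} has used the
measure classification to count the solutions of
$q\|q\alpha\|\|q\beta\|<\eps$ outside a set of small dimension. For the
related action of $\times a,\times b$ on the circle, effective results were
obtained by Bourgain, Lindenstrauss, Michel and Venkatesh \cite{BLMV}.

Recently Badziahin, Pavlenkov and Zorin \cite{BPZ} showed that the
exceptional set of the $p$-adic Littlewood conjecture is either empty or of
positive Hausdorff measure for the gauge function $1/\log(1/r)$. They
proposed to attack both the $p$-adic and the classical conjecture by
confronting lower bounds of this kind with upper bounds that go beyond
dimension zero.

In this paper we establish such an upper bound for the classical conjecture.
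Theorem~\ref{thm:main} below states that
\begin{equation}\label{eq:intro-main}
 \log N(\eps,Q)\leq\eps^{-C}\exp\bigl(C(\log\log Q)^{3/4}\bigr).
\end{equation}
The second factor grows more slowly than every power of $\log Q$, and a power
of $\eps$ is unavoidable (Remark~\ref{rem:eps}). The estimate and its proof
have the following consequences.
\begin{itemize}
\item The set $E$ is null for the gauge $\exp(-(\log(1/r))^s)$ for every
$s>0$, and for still larger gauges (Corollary~\ref{cor:gauge}).
\item The conjecture holds with an extra factor $(\log q)^\lambda$ outside a
set that is null for the same gauge, as soon as $s>C\lambda$
(Corollary~\ref{cor:rate}).
\item If the partial quotients of $\alpha$ contain at least $\exp(m^s)$
different blocks of length $m$, for some $s>0$ and infinitely many $m$, then
\eqref{eq:lc} holds for every $\beta$ (Corollary~\ref{cor:words}). The
corresponding consequence of \cite{EKL} needs exponentially many blocks; see
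\cite{Lin}.
\item Minkowski's bound for ideal classes can be improved by any fixed factor
in all but $\exp((\log X)^{o(1)})$ totally real cubic fields of discriminant
at most $X$ (Corollary~\ref{cor:fields}). Einsiedler, Lindenstrauss, Michel
and Venkatesh \cite{ELMV} obtained this with $X^{o(1)}$ exceptions.
\end{itemize}

We briefly describe the proof. An orbit of the diagonal group is a plane.
Given many bounded pieces of orbits, we choose one at random and attach to
each hexagon in this plane the amount of information that the hexagon reveals
about our choice. The main local fact is that two sides meeting at an angle
of $60^\circ$ cannot both be expensive to move. This is a finite relative of
the high entropy method of Einsiedler and Katok \cite{EKa}, and it rests on
the same commutator relation. It implies that, after a cheap enlargement,
fewer than six hexagons cannot surround a hole. The intersection graph of a
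cover by hexagons is then non-positively curved in the sense of Chepoi
\cite{Chepoi} and of Januszkiewicz and \'Swi\k{a}tkowski \cite{JS}. The
isoperimetric inequality for such graphs shows that the information in a
large hexagon is bounded by that in a few very small ones. Arithmetic enters
once, through a count of units in a cubic field. This step is related to the
exclusion of exceptional returns in \cite{EKL}. Neither the low entropy
method nor Ratner's theorem is needed.

\paragraph{Further questions.}
Our result stops short of the gauges $(\log(1/r))^{-A}$ considered in
\cite{BPZ}. To reach them one would have to replace the right-hand side of
\eqref{eq:intro-main} by $O_\eps(\log\log Q)$, and we do not know how to do
this. The method also says nothing about the $p$-adic conjecture, because
$\SL_2(\R)\times\SL_2(\Q_p)$ lacks the commutator relation that we use.

\section{Hausdorff Measures of the Exceptional Set}

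\subsection{Gauge functions and the main result}

A gauge function is a continuous non-decreasing function $h$ on $[0,\infty)$
that vanishes only at $0$. We specify gauge functions only for small $r>0$.
The Hausdorff measure $\Haus^h$ is countably subadditive, and $\Haus^h(S)=0$
if $S$ has countable covers $\{U_i\}$ with $\sum_ih(\diam U_i)$ arbitrarily
small. Unless a subscript says otherwise, the constants implied by $O(\cdot)$,
$\ll$ and $\asymp$ are absolute and effective.

\begin{theorem}\label{thm:main}
There is an effective absolute constant $C$ such that, for all
$0<\eps\leq1/2$ and $Q\geq16$,
\[
 \log N(\eps,Q)\leq\eps^{-C}\exp\bigl(C(\log\log Q)^{3/4}\bigr).
\]
\end{theorem}

In Section~\ref{sec:reduction} we reduce Theorem~\ref{thm:main} to a counting
theorem, which is proved in Section~\ref{sec:count}. We first draw two
conclusions.

\begin{corollary}\label{cor:gauge}
If $\theta>3/4$ and $h(r)=\exp\bigl(-\exp((\log\log(1/r))^\theta)\bigr)$,
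then $\Haus^h(E)=0$. In particular, the same holds for
$h(r)=\exp(-(\log(1/r))^s)$ with any $s>0$.
\end{corollary}

\begin{proof}[Proof of Corollary~\ref{cor:gauge}]
Both coordinates of a point of $E$ are irrational. Hence $E$ is the union of
the integer translates of the sets $\bigcap_QE(1/j,Q)$ with $j\geq2$. By
Theorem~\ref{thm:main}, $N(1/j,Q)\,h(\sqrt2/Q)\to0$ as $Q\to\infty$.
\end{proof}

\begin{corollary}\label{cor:rate}
Let $\lambda>0$ and $s>C\lambda$, where $C$ is the constant of
Theorem~\ref{thm:main}. Then
\[
 \liminf_{q\to\infty}q(\log q)^\lambda\|q\alpha\|\|q\beta\|=0
\]
outside a set of zero $\Haus^h$-measure, where $h(r)=\exp(-(\log(1/r))^s)$.
\end{corollary}

\begin{proof}[Proof of Corollary~\ref{cor:rate}]
For each exceptional pair in $[0,1]^2$ there is $j\geq2$ such that the pair
lies in $E(j^{-1}(\log Q)^{-\lambda},Q)$ for all $Q\geq16$. For fixed $j$,
this set is covered by $\exp((\log Q)^{C\lambda+o(1)})$ squares of side $1/Q$.
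\end{proof}

\begin{remark}\label{rem:eps}
The complement of $E(\eps,Q)$ in the unit square has area
$O(\eps\log Q\log(Q/\eps))$. Thus $N(\eps,Q)\geq Q^2/2$ when
$Q=\exp(c\eps^{-1/2})$ and $c$ and $\eps$ are small. The polynomial dependence
on $\eps$ in Theorem~\ref{thm:main} is therefore necessary.
\end{remark}

\subsection{Reduction to bounded pieces of orbits}\label{sec:reduction}

Let $\fa=\{a\in\R^3:a_1+a_2+a_3=0\}$ and
$D(a)=\diag(2^{a_1},2^{a_2},2^{a_3})$. The six linear forms
$\chi_{ij}(a)=a_i-a_j$, $i\ne j$, are the \emph{roots}. A point of $\fa$ is
\emph{integral} if all roots take integer values at it. We use the norm
$|a|=\max_\chi\chi(a)$ on $\fa$ and write $\B(a,r)$ for its closed balls. For
all other vectors $|\cdot|$ is the Euclidean norm, and for matrices it is the
operator norm.

Let $K\geq2$ and $g\in\SL_3(\R)$. A matrix $\gamma\in\SL_3(\Z)$ is
\emph{reduced for $g$ at $a$} if
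\[
 |D(a)g\gamma|\leq K\qquad\text{and}\qquad|(D(a)g\gamma)^{-1}|\leq K .
\]
In this case the lattice $D(a)g\Z^3$ and its dual have no non-zero vector
shorter than $1/K$. Conversely, if $D(a)g\Z^3$ has no non-zero vector shorter
than $\eps^{1/3}$, then Minkowski's second theorem provides a reduced matrix
with $K=\eps^{-O(1)}$. We say that $g$ is \emph{$K$-bounded on}
$\cD\subseteq\fa$ if it has a reduced matrix at every integral point of $\cD$.

For integral $a,b\in\cD$, let $\cN_K(\cD;a,b)$ be the number of matrices of
the form $\gamma^{-1}\gamma'$, where $\gamma$ and $\gamma'$ are reduced at $a$
and $b$ respectively for some $g$ that is $K$-bounded on $\cD$. This number is
unchanged if $\cD,a,b$ are translated by an integral point, and it does not
increase when $\cD$ grows. Clearly
\begin{equation}\label{eq:trivial}
 \cN_K(\cD;a,b)\leq\bigl(K2^{|a-b|}\bigr)^{O(1)},
 \qquad
 \cN_K(\cD;a,b)\leq\cN_K(\cD;a,a')\,\cN_K(\cD;a',b)
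\end{equation}
for every integral $a'\in\cD$.

\begin{theorem}\label{thm:count}
There are effective absolute constants $c,C>0$ such that
\[
 \log\cN_K(\B(0,n);a,b)\leq K^C\exp\bigl(C(\log n)^{3/4}\bigr)
\]
for all $K\geq2$, all integers $n\geq2$ and all integral $a,b\in\B(0,cn)$.
\end{theorem}

The Littlewood conjecture concerns a triangle, including its boundary. Put
\[
 a(s,t)=(-s-t,s,t),\qquad \cT_n=\{a(s,t):s,t\geq0,\ s+t\leq n\}.
\]

\begin{corollary}\label{cor:triangle}
With a larger constant $C$, the bound of Theorem~\ref{thm:count} holds for
$\log\cN_K(\cT_n;a,b)$ for all integral $a,b\in\cT_n$.
\end{corollary}

\begin{proof}[Proof of Corollary~\ref{cor:triangle}]
Move from $a$ in a straight line to the centre of $\cT_n$. After travelling a
distance $s$ we are at distance $\gg s$ from the boundary. Stop at the
distances $s_0(1+c')^j$ and at the centre, where $s_0$ is a large constant and
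$c'$ is a small one, and round the stops to integral points. Do the same from
$b$. This joins $a$ to $b$ by $O(\log n)$ integral points of $\cT_n$. Two
consecutive points are either at distance $O(1)$, or lie in a ball
$\B(o,cr)$ with $o$ integral, $r\geq2$ an integer and
$\B(o,r)\subseteq\cT_n$. Now apply \eqref{eq:trivial} and
Theorem~\ref{thm:count}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, assuming Theorem~\ref{thm:count}]
Let $n=\lfloor\log_2Q\rfloor$. For $(\alpha,\beta)\in E(\eps,Q)$ put
\begin{equation}\label{eq:g}
 g_{\alpha,\beta}=\begin{pmatrix}1&0&0\\-\alpha&1&0\\-\beta&0&1\end{pmatrix}.
\end{equation}
The lattice $D(a(s,t))g_{\alpha,\beta}\Z^3$ consists of the vectors
$(2^{-s-t}q,\,2^s(p_1-q\alpha),\,2^t(p_2-q\beta))$. If $a(s,t)\in\cT_n$, a
non-zero vector shorter than $\eps^{1/3}$ would have $0<|q|\leq Q$ and
$|q|\|q\alpha\|\|q\beta\|<\eps$. Hence $g_{\alpha,\beta}$ is $K$-bounded on
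$\cT_n$ with $K=\eps^{-O(1)}$, and the identity is reduced for it at $0$.

Let $s=\lfloor n/2\rfloor$, and group the pairs according to a choice of
reduced matrix at $a(s,s)$. The number of groups is bounded by
Corollary~\ref{cor:triangle}. For two pairs in the same group,
\[
 \bigl|D(a(s,s))\,g_{\alpha',\beta'}\,g_{\alpha,\beta}^{-1}\,D(a(s,s))^{-1}\bigr|
 \leq K^2 .
\]
Thus $|\alpha-\alpha'|$ and $|\beta-\beta'|$ are at most
$K^22^{-3s}\ll K^2/Q$, and each group is covered by $O(K^4)$ squares of side
$1/Q$.
\end{proof}

\section{Counting Bounded Pieces of Diagonal Orbits}\label{sec:count}

Throughout this section logarithms are to base $2$. We fix $K$, $n$ and two
integral points $a_*,b_*\in\B(0,cn)$, and put
\[
 \B=\B(0,n),\qquad L=\log(Kn).
\]
By \eqref{eq:trivial}, we may assume that $a_*\ne b_*$ and that $n$ exceeds
any given absolute constant.

\subsection{The information in a hexagon}

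For each matrix counted by $\cN_K(\B;a_*,b_*)$, choose $g$ and reduced
matrices $\gamma(a)$ for $g$ at all integral $a\in\B$, so that
$\gamma(a_*)^{-1}\gamma(b_*)$ is the given matrix. Let $\Omega$ be the finite
set of these choices, which we may assume to be non-empty. Give it the uniform
probability $\Prob$. Then
\[
 M(a)=D(a)g\gamma(a),\qquad T(a,b)=\gamma(a)^{-1}\gamma(b)
\]
are random matrices, and $M(b)=D(b-a)M(a)T(a,b)$. When we compare two elements
$\omega,\omega'\in\Omega$, a prime marks the values at $\omega'$, and we write
$R(a)=M'(a)M(a)^{-1}$. Then
\begin{equation}\label{eq:key}
 D(b-a)R(a)D(a-b)=M'(b)\,T'(a,b)^{-1}T(a,b)\,M(b)^{-1}.
\end{equation}
We use this identity in both directions. If $T'(a,b)=T(a,b)$, then the
left-hand side has norm at most $K^2$. If the left-hand side has norm
$K^{O(1)}$, then for given $\omega$ there are only $K^{O(1)}$ possibilities
for the integer matrix $T'(a,b)$.

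For random variables $X,Y$ on $\Omega$, define the functions
\[
 I(X)(\omega)=-\log\Prob\bigl(X=X(\omega)\bigr),\qquad
 I(X\mid Y)=I(X,Y)-I(Y)\geq0 .
\]
Write $X\prec Y$ if $X$ takes at most $2^{O(L)}$ values on each level set of
$Y$. A statement holds \emph{typically} if it fails with probability
$O(2^{-100L})$.

\begin{lemma}\label{lem:info}
If $X$ takes at most $N$ values on each level set of $Y$, then typically
$I(X\mid Y)\leq\log N+O(L)$. If $Z\prec Y$ and $X\prec(W,Y)$, then typically
\[
 I(X)-I(Y)\leq I(W\mid Z)+O(L).
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:info}]
The mean of $2^{I(X\mid Y)}$ is at most $N$, so the first claim is Markov's
inequality. Likewise the mean of $2^{I(W\mid Y,Z)-I(W\mid Z)}$ is at most $1$,
so typically $I(W\mid Y,Z)\leq I(W\mid Z)+O(L)$. It remains to note that
\[
 I(X)-I(Y)\leq I(Z\mid Y)+I(W\mid Y,Z)+I(X\mid W,Y,Z).\qedhere
\]
\end{proof}

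A \emph{hexagon} is a non-empty set of the form
$\{a\in\fa:\chi(a)\leq n_\chi\text{ for all roots }\chi\}$ with integers
$n_\chi$. It may have fewer than six sides, and may be a segment or a point.
Its vertices are integral. Its sides are parallel to the six \emph{wall
directions} $\pm v_1,\pm v_2,\pm v_3$, where $v_i$ is the orthogonal
projection to $\fa$ of the $i$th standard basis vector $e_i$. A non-empty
intersection of hexagons is a hexagon. We put $\chi(A)=\max_{a\in A}\chi(a)$.
We write $[S]$ for the smallest hexagon containing a set $S$ of integral
points, and $A\vee B$ for the smallest hexagon containing $A$ and $B$. For
example, $[a,b]$ is a possibly degenerate parallelogram of diameter $|a-b|$
with $a$ and $b$ as opposite vertices.

For a finite set $S\subseteq\B$ of integral points, let
$X_S=(T(a,b))_{a,b\in S}$. For a hexagon $A\subseteq\B$, let $X_A$ be the
variable attached in this way to its set of vertices, and put
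\[
 f(A)=I(X_A)\geq0 .
\]
Since $T(a_*,b_*)$ is injective on $\Omega$, we have everywhere on $\Omega$
\begin{equation}\label{eq:goal}
 f[a_*,b_*]=\log\cN_K(\B;a_*,b_*).
\end{equation}

\begin{lemma}\label{lem:hull}
If $S,S'\subseteq\B$ are sets of $O(1)$ integral points and
$S'\subseteq[S]$, then $X_{S\cup S'}\prec X_S$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:hull}]
Fix $a\in S$ and let $X_S(\omega)=X_S(\omega')$. For $i\ne j$, the $(i,j)$
entry of the left-hand side of \eqref{eq:key} is
$2^{\chi_{ij}(b-a)}R(a)_{ij}$, and the diagonal entries do not depend on $b$.
All entries are bounded by $K^2$ for $b\in S$, and therefore for $b\in[S]$.
Hence $T'(a,b)$ has $K^{O(1)}$ possible values for each integral $b\in[S]$.
\end{proof}

\begin{lemma}\label{lem:basic}
Let $A,B,A_0\subseteq\B$ be hexagons with $A_0\subseteq A\cap B$. Then
typically
\begin{align}
 f(A)&\ll\diam A+L,\label{eq:F1}\\
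 f(A_0)&\leq f(A)+O(L),\label{eq:F2}\\
 f(A\vee B)&\leq f(A)+f(B)-f(A_0)+O(L).\label{eq:F3}
\end{align}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:basic}]
The first two estimates follow from \eqref{eq:trivial} and
Lemmas~\ref{lem:info} and~\ref{lem:hull}. The hexagons $A$ and $B$ share an
integral point, so Lemma~\ref{lem:hull} gives $X_{A\vee B}\prec(X_A,X_B)$. It
also gives $X_{A_0}\prec X_A$ and $X_{A_0}\prec X_B$. Thus typically
\[
 f(A\vee B)-f(A)\leq I(X_B\mid X_{A_0})+O(L)\leq f(B)-f(A_0)+O(L).\qedhere
\]
\end{proof}

\subsection{Two parallel segments}

The next lemma is the arithmetic input. It says that two long parallel
segments almost determine the passage from one to the other.

\begin{lemma}\label{lem:parallel}
There is an absolute constant $c_0\in(0,1)$ with the following property. Let
$v$ be a wall direction, let $\ell\geq L/c_0$ be an even integer, and let $a,b$
be integral points with $|a-b|\leq c_0\ell$. If the segments $[a,a+\ell v]$ and
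$[b,b+\ell v]$ lie in $\B$, then typically
\begin{equation}\label{eq:F4}
 f[a,b]\leq f[a,a+\ell v]+f[b,b+\ell v]+O(L).
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:parallel}]
By Lemmas~\ref{lem:info} and~\ref{lem:hull} it is enough to show that
\[
 T(a,b)\prec\bigl(T(a,a+\ell v),\,T(b,b+\ell v)\bigr).
\]
We may assume that $v=\pm v_3$. Fix $\omega$, and let $\omega'$ range over
the level set of the pair on the right that contains $\omega$. Put
$N=K2^{|a-b|}\leq2^{2c_0\ell}$ and
\[
 R_a=D(\ell v/2)R(a)D(-\ell v/2),\qquad R_b=D(\ell v/2)R(b)D(-\ell v/2).
\]
Apply \eqref{eq:key} at both ends of each segment. We find that all entries of
$R_a^{\pm1}$ and $R_b^{\pm1}$ are bounded by $K^2$, and that the entries in
positions $(1,3),(2,3),(3,1),(3,2)$ are bounded by $K^22^{-\ell/2}$.

Let $F=D(\ell v/2)M(a)$. Then $\Lambda=F\Z^3=M(a+\ell v/2)\Z^3$ is the lattice
of $\omega$ at the midpoint of the first segment. The matrix
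\[
 u=F\,T'(a,b)T(a,b)^{-1}F^{-1}=R_a^{-1}D(a-b)R_bD(b-a)
\]
is an automorphism of $\Lambda$ of determinant one, and it determines
$T'(a,b)$. It satisfies
\begin{equation}\label{eq:eigen}
 |u^{\pm1}|\leq N^{O(1)},\qquad|ue_3-u_{33}e_3|\leq N^{O(1)}2^{-\ell/2}.
\end{equation}

We claim that an endomorphism $m$ of $\Lambda$ with $|m|\leq N^{O(1)}$ and
$|me_3|\leq N^{O(1)}2^{-\ell/6}$ is zero, provided that $c_0$ is small.
Otherwise some row $\xi$ of $M(a+\ell v/2)^{-1}m$ is a non-zero vector of the
dual lattice of $\Lambda$, with $|\xi|\leq N^{O(1)}$ and
$|\xi_3|\leq N^{O(1)}2^{-\ell/6}$. Let $t=\lfloor\ell/6\rfloor$. Then
\[
 \xi D(tv_3)=\bigl(2^{-t/3}\xi_1,\,2^{-t/3}\xi_2,\,2^{2t/3}\xi_3\bigr)
\]
belongs to the dual lattice at the point $a+\ell v/2-tv_3\in\B$. Its length is
at most $N^{O(1)}2^{-\ell/18}<1/K$, which is impossible.

By \eqref{eq:eigen}, the claim applies to $m=u_1u_2-u_2u_1$ for any two of our
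matrices, so they all commute. Next, the characteristic polynomial of $u$
annihilates $u$, so by \eqref{eq:eigen} its value at $u_{33}$ is at most
$N^{O(1)}2^{-\ell/2}$ in modulus. One of its monic irreducible factors
$P\in\Z[x]$ therefore has $|P(u_{33})|\leq N^{O(1)}2^{-\ell/6}$, and the claim
gives $P(u)=0$. The degree of $P$ must then divide $3$. So either $u=1$ or
$\Q[u]$ is a cubic field.

If some $u$ differs from $1$, then all our matrices lie in the field that it
generates, since they commute with it. They are units whose conjugates have
moduli between $N^{-O(1)}$ and $N^{O(1)}$. Sort them by the dyadic intervals
containing these three moduli. The quotient of two units in one class is an
algebraic integer of degree at most $3$ with all conjugates bounded by $2$, so
each class has $O(1)$ elements. Hence there are $O((\log N)^3)\leq2^{O(L)}$
matrices $u$.
\end{proof}

\subsection{Two segments at an acute angle}

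Let $C_0$ be a sufficiently large absolute constant, and put
\[
 \eta=\frac1{C_0K^{24}L},\qquad\delta=\frac{C_0L}{\eta},\qquad
 \Delta=10\delta^2=10\,C_0^4K^{48}L^4 .
\]
The implied constants in this subsection do not depend on $C_0$.

Let $\chi,\psi$ be roots whose sum is a root, and let $o$ be an integral point.
Denote by $\langle p,q\rangle$ the point at which $\chi=\chi(o)+p$ and
$\psi=\psi(o)+q$. Let $w\geq1$ be an integer such that $o$,
$\langle2w,0\rangle$ and $\langle0,2w\rangle$ lie in $\B$. These three points
form an equilateral triangle. For integers $0\leq j\leq w$, put
\begin{align*}
 F_1(j)&=f\bigl[o,\langle2w,0\rangle,\langle2w-j,j\rangle\bigr]
        -f\bigl[o,\langle2w,0\rangle\bigr],\\
 F_2(j)&=f\bigl[o,\langle0,2w\rangle,\langle j,2w-j\rangle\bigr]
        -f\bigl[o,\langle0,2w\rangle\bigr].
\end{align*}
These are the costs of thickening the two sides at $o$ inwards by $j$.

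\begin{lemma}[Acute Angle Lemma]\label{lem:acute}
Outside a set of probability $O(2^{-90L})$,
\begin{equation}\label{eq:F5}
 \min\{F_1(w),F_2(w)\}\leq\Delta .
\end{equation}
\end{lemma}

We first express the statement in terms of points and lines. After permuting
the coordinates, and interchanging $\chi$ and $\psi$ if necessary, we may
assume that $\chi=\chi_{12}$ and $\psi=\chi_{23}$. Write
$D(p,q)=D(\langle p,q\rangle-o)$ and
\[
 u(x,y,z)=\begin{pmatrix}1&-x&-z\\0&1&-y\\0&0&1\end{pmatrix}.
\]
Then
\begin{equation}\label{eq:heis}
\begin{aligned}
 D(p,q)\,u(x,y,z)\,D(p,q)^{-1}&=u(2^px,\,2^qy,\,2^{p+q}z),\\
 u(x',y',z')\,u(x,y,z)^{-1}&=u\bigl(x'-x,\ y'-y,\ (x'-x)y+z'-z\bigr).
\end{aligned}
\end{equation}
Divide $\Omega$ into $K^{O(1)}$ \emph{pieces}, on each of which
$|M(o)M_0^{-1}-1|\leq1/100$ for some fixed $M_0\in\SL_3(\R)$. On each piece we
can write
\[
 M(o)=G\,u(x,y,z)\,M_0,
\]
where $G$ is lower triangular and close to the identity, and
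$|x|,|y|,|z|<1/2$. We picture $\omega$ as the line of slope $x$ and intercept
$z$, together with the point $(y,xy+z)$ on this line.

Let $p,q\geq0$ be integers with $p+q\leq2w$. Conjugation by $D(p,q)$ does not
increase the entries of a lower triangular matrix, so
$|D(p,q)G^{\pm1}D(p,q)^{-1}|\leq2$. Consequently the lattice
\begin{equation}\label{eq:model}
 D(p,q)\,u(x,y,z)\,M_0\Z^3
\end{equation}
has a basis of vectors of length at most $2K$, and has no non-zero vector
shorter than $1/(2K)$. Moreover, for two elements of the same piece,
\begin{equation}\label{eq:size}
 |D(p,q)R(o)D(p,q)^{-1}|\asymp
 1+2^p|x'-x|+2^q|y'-y|+2^{p+q}|(x'-x)y+z'-z| .
\end{equation}
Write $\lfloor x\rfloor_j=2^{-j}\lfloor2^jx\rfloor$ and define
\[
 Z(p,q)=\Bigl(\text{the piece},\ \lfloor x\rfloor_p,\ \lfloor y\rfloor_q,\
 \bigl\lfloor x\lfloor y\rfloor_q+z\bigr\rfloor_{p+q}\Bigr).
\]
This variable specifies a dyadic interval of length $2^{-q}$ containing $y$,
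and it specifies the line over that interval with vertical error
$O(2^{-p-q})$. By \eqref{eq:key} and \eqref{eq:size},
\begin{equation}\label{eq:dictionary}
 Z(p,q)\prec T(o,\langle p,q\rangle)\prec Z(p,q).
\end{equation}

We need two auxiliary facts. The first says that the lines cannot form a long
ladder. Put $\kappa=\lceil6\log K\rceil+\kappa_0$, where $\kappa_0$ is a large
absolute integer chosen before $C_0$, and put $k=2^{2\kappa+3}\ll K^{12}$.

\begin{lemma}\label{lem:ladder}
Let $\kappa\leq p,q\leq w$. No piece contains elements with coordinates
$(x_j,y_j,z_j)$, $0\leq j\leq k$, such that $|x_j-x_0|\leq2^{-p}$ and
$|y_j-y_0|\leq2^{-q}$ for all $j$, and such that the numbers
\[
 s_j=2^{p+q}\bigl((x_j-x_0)y_0+z_j-z_0\bigr)
\]
satisfy $1/2\leq s_{j+1}-s_j\leq6$ for all $j<k$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:ladder}]
Suppose that such elements exist. Let $\sigma=2^{-\kappa}$, and let $\Lambda_j$
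be the lattice \eqref{eq:model} of the $j$th element at $(p-\kappa,q-\kappa)$.
By \eqref{eq:heis},
\[
 \Lambda_j=u\bigl(O(\sigma),\,O(\sigma),\,\sigma^2s_j\bigr)\Lambda_0 .
\]
Choose $\zeta\in\Lambda_0$ within distance $3K$ of $(10K,0,10K)$. Since
$s_0=0$ and $\sigma^2s_k\geq4$, there is $j$ with
$|\zeta_1-\sigma^2s_j\zeta_3|\ll K\sigma^2$. The image of $\zeta$ in
$\Lambda_j$ has first coordinate $O(K\sigma)$, and its other coordinates are
$O(K)$. Apply $D(\kappa,0)=\diag(\sigma^{-2/3},\sigma^{1/3},\sigma^{1/3})$. We
obtain a non-zero vector of length $O(K\sigma^{1/3})$ in the lattice
\eqref{eq:model} at $(p,q-\kappa)$. For large $\kappa_0$ this is shorter than
$1/(2K)$, a contradiction.
\end{proof}

The second fact finds a well separated Cantor set in any large set. Fix
$\vartheta>0$. A \emph{tree of depth $0$} is a single point of $\vartheta\Z$.
A \emph{tree of depth $d$} is the union of two trees of depth $d-1$, its left
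and right branches, which are separated by a gap at least $100$ times as long
as the largest of $\vartheta$ and their diameters.

\begin{lemma}\label{lem:tree}
Let $t\geq1$ be an integer. A subset of $\vartheta\Z$ of diameter at most
$2^t\vartheta$ with at least $(10^5t)^d$ elements contains a tree of depth $d$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:tree}]
We may take $\vartheta=1$ and $d\geq1$. Let the set have $N$ elements, and let
$J$ be a shortest dyadic interval containing at least $N/10^4$ of them. Then
$|J|\geq1$, and every dyadic interval of length $|J|$ contains fewer than
$2N/10^4$ elements. So at least $N/2$ elements are further than $1000|J|$ from
$J$. For some $j$ with $2^{j+1}>1000|J|$, at least $N/(2t)$ of these have
distance from $J$ in $[2^j,2^{j+1})$. At least $N/(400t)$ of the latter lie in
one interval $J'$ of length $2^j/100$. By induction we find trees of depth
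$d-1$ in $J$ and among these elements of $J'$. Their union is a tree of depth
$d$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:acute}]
We show that if both costs are large, then the lines contain a ladder.

\medskip\noindent\emph{Step 1: choice of scales.}
The variable $Z(2w,0)$ specifies the line, and $Z(0,2w)$ specifies the point,
with error $O(2^{-2w})$. Hence
\[
 Z(2w-j,j)\prec\bigl(Z(2w,0),\lfloor y\rfloor_j\bigr),\qquad
 Z(j,2w-j)\prec\bigl(Z(0,2w),\lfloor x\rfloor_j\bigr).
\]
Combine this with \eqref{eq:dictionary} and Lemmas~\ref{lem:info}
and~\ref{lem:hull}. Outside a set of probability $O(2^{-90L})$, we have for all
$0\leq p\leq p'\leq w$ and $0\leq q\leq q'\leq w$
\begin{align}
 F_1(q')-F_1(q)-O(L)&\leq I\bigl(\lfloor y\rfloor_{q'}\mid Z(p,q)\bigr)
   \leq q'-q+O(L),\label{eq:inc1}\\
 F_2(p')-F_2(p)-O(L)&\leq I\bigl(\lfloor x\rfloor_{p'}\mid Z(0,2w),Z(p,q)\bigr)
   \leq p'-p+O(L).\label{eq:inc2}
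\end{align}
In particular, $F_1$ and $F_2$ increase by at most $O(L)$ in each unit step.
They vanish at $0$.

Consider $\omega$ that satisfies \eqref{eq:inc1} and \eqref{eq:inc2} but not
\eqref{eq:F5}. Then $w>\kappa$ and $F_i(\kappa)\leq O(\kappa L)$. Let $t$ be
the least length of an integer interval in $[\kappa,w]$ over which $F_1$ or
$F_2$ increases by at least $\delta$. Since $t\gg\delta/L$, we may assume that
$t$ exceeds any given absolute constant.

The automorphism of $\SL_3(\R)$ that takes the inverse transpose and reverses
the order of the coordinates preserves our setting. It interchanges
$\chi_{12}$ with $\chi_{23}$, and $F_1$ with $F_2$. It therefore suffices to
bound the probability of those $\omega$ for which
\[
 F_1(q+t)-F_1(q)\geq\delta\qquad\text{for some }q\text{ with }
 \kappa\leq q\leq w-t .
\]
Let $J=3\lceil\delta\rceil$. Since $F_2(w)>10\delta^2$, we can choose
$\kappa=p_0<p_1<\dots<p_J\leq w$ successively so that
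$\delta\leq F_2(p_{j+1})-F_2(p_j)\leq2\delta$. The minimality of $t$ gives
$p_{j+1}-p_j\geq t$. Put $Y=\lfloor y\rfloor_{q+t}$. By \eqref{eq:inc1}, the
numbers $\lambda_j=I(Y\mid Z(p_j,q))(\omega)$ lie between $\delta/2$ and
$2^{O(L)}$. As $\eta J\geq3C_0L$, there is $j\leq J-3$ with
$\lambda_j\leq(1+\eta)\lambda_{j+3}$.

Set $p=p_j$, $p'=p_{j+1}$, $p''=p_{j+3}$ and
$\lambda=\lfloor\lambda_{j+3}\rfloor$. Then
\begin{equation}\label{eq:params}
 p''\geq p'+2t,\qquad \eta\lambda\geq C_0L/3,
\end{equation}
and $\omega$ belongs to the set $\cG\subseteq\Omega$ defined by the
inequalities
\begin{align}
 I\bigl(Y\mid Z(p,q)\bigr)&\leq(1+2\eta)\lambda,\label{eq:G1}\\
 I\bigl(Y\mid Z(p'',q)\bigr)&\geq\lambda,\label{eq:G2}\\
 I\bigl(\lfloor x\rfloor_{p'}\mid Z(0,2w),Z(p,q)\bigr)&\geq\delta/2.\label{eq:G3}
\end{align}
There are $O(2^{6L})$ possible values of $(p,p',p'',q,t,\lambda)$. So it is
enough to prove that $\Prob(\cG)\leq2^{-100L}$ for each of them. Fix one, and
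suppose that $\Prob(\cG)>2^{-100L}$.

\medskip\noindent\emph{Step 2: two lines through one point.}
Choose $\omega_0$ and $\omega_1$ with law $\Prob$, so that they have the same
value of $(Z(0,2w),Z(p,q))$ and are independent given this value. Let $x_0$ and
$x_1$ be their slopes. Both lie in $\cG$ with probability at least
$\Prob(\cG)^2$. By \eqref{eq:G3}, the probability that this happens and
$|x_1-x_0|\leq2^{-p'}$ is at most $3\cdot2^{-\delta/2}$. Also
$|x_1-x_0|<2^{-p}$. Hence, for some integer $p^*$ with $p<p^*\leq p'$, the event
\[
 \omega_0,\omega_1\in\cG,\qquad2^{-p^*}<x_1-x_0\leq2^{1-p^*}
\]
has probability at least $2^{-O(L)}$. Let $\nu$ be the law of the pair
conditioned on this event. We write $\sH$ and $\sI$ for Shannon entropy and
mutual information with respect to $\nu$.

The two members of a pair have the same $Y$ and the same $Z(p,q)$. Put
\[
 Z_i=Z(p'',q)(\omega_i),\qquad
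 V=\bigl(Z(p,q),\,\lfloor x_0\rfloor_{p^*+10},\,\lfloor x_1\rfloor_{p^*+10}\bigr).
\]
Each marginal of $\nu$ is at most $2^{O(L)}\Prob$, so its relative entropy with
respect to $\Prob$ is $O(L)$. By \eqref{eq:G2} and the chain rule for relative
entropy, $\sH(Y\mid Z_i)\geq\lambda-O(L)$. Given $Z_i$, the variable $V$ takes
$O(1)$ values. Thus
\begin{equation}\label{eq:lower}
 \sH(Y\mid V)\geq\sH(Y\mid Z_i,V)\geq\lambda-O(L).
\end{equation}
By \eqref{eq:G1}, $Y$ takes at most $2^{(1+2\eta)\lambda}$ values for each value
of $V$. In view of \eqref{eq:params}, we conclude that
\begin{equation}\label{eq:mutual}
 \sI(Y;Z_i\mid V)\leq3\eta\lambda\qquad(i=0,1).
\end{equation}

\medskip\noindent\emph{Step 3: an almost independent bit.}
Let $\vartheta=2^{-q-t}$ and
$d=\lfloor\lambda/(2\log(10^5t))\rfloor\gg\lambda/L$. For each value of $V$ we
decompose the conditional law of $Y$ as follows. As long as its support has at
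least $2^{\lambda/2}$ points, find a tree of depth $d$ in the support by
Lemma~\ref{lem:tree}, and subtract the largest possible multiple of the uniform
measure on this tree. The law is thereby written as a mixture of uniform
measures on trees and a remainder supported on fewer than $2^{\lambda/2}$
points.

Let $\tau$ be the label of the component, drawn given $(Y,V)$ independently of
everything else. If $\mu$ is the probability of the remainder, then
\[
 \sH(Y\mid V)\leq1+\mu\lambda/2+(1-\mu)(1+2\eta)\lambda ,
\]
so $\mu\leq1/2$ by \eqref{eq:lower}. Moreover,
$\sI(Y;Z_i\mid V,\tau)\leq\sI(Y,\tau;Z_i\mid V)=\sI(Y;Z_i\mid V)$.

On a tree, $Y$ is coded by $d$ independent fair bits, which record the
successive choices of branch. By \eqref{eq:mutual} and the chain rule, we can
fix $V$, a tree and an initial string of fewer than $d$ bits so that, under the
resulting conditional law $\nu^*$, the next bit $\xi$ satisfies
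\[
 \sI(\xi;Z_0)+\sI(\xi;Z_1)\leq12\eta\lambda/d\ll\eta L .
\]
Let $\nu_0$ and $\nu_1$ be $\nu^*$ conditioned on the left and on the right
branch. By Pinsker's inequality, for each $i$ the laws of $Z_i$ under $\nu_0$ and
$\nu_1$ differ in total variation by $O(\sqrt{\eta L})=O(C_0^{-1/2}K^{-12})$.

\medskip\noindent\emph{Step 4: the ladder.}
We couple $\nu_0$ to $\nu_1$ so as to preserve $Z_1$, then $\nu_1$ to $\nu_0$ so
as to preserve $Z_0$, and repeat this $k$ times. Since $k\ll K^{12}$, all $2k$
couplings succeed with positive probability. So there are pairs
$\pi_0,\dots,\pi_{2k}$, alternately in the supports of $\nu_0$ and $\nu_1$, with
\[
 Z_1(\pi_{2j})=Z_1(\pi_{2j+1}),\qquad Z_0(\pi_{2j+1})=Z_0(\pi_{2j+2})
 \qquad(0\leq j<k).
\]
Let $\rho$ be the gap between the two branches, so that
$100\vartheta\leq\rho<2^{-q}$. Let $\bar x$ be the common value of
$\lfloor x_0\rfloor_{p^*+10}$. For a pair $\pi$ whose first member has the point
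$(y,e)$, put $\Phi(\pi)=e-\bar xy$.

Both lines of $\pi$ pass within $O(2^{-2w})$ of this point. Two lines with the
same $Z_i$ agree up to $O(2^{-p''-q})$ over the interval that contains all our
abscissae. By \eqref{eq:params}, both errors are $O(2^{-t}2^{-p^*}\rho)$, which
is negligible compared with $2^{-p^*}\rho$. Up to such errors, the point moves as
follows. From $\pi_{2j}$ to $\pi_{2j+1}$ it moves to the right, by between
$0.99\rho$ and $1.03\rho$, along a line whose slope exceeds $\bar x$ by between
$2^{-p^*}$ and $2.01\cdot2^{-p^*}$. From $\pi_{2j+1}$ to $\pi_{2j+2}$ it moves
back along a line whose slope is within $2^{-p^*-10}$ of $\bar x$. Therefore
\[
 0.9\cdot2^{-p^*}\rho\leq\Phi(\pi_{2j+2})-\Phi(\pi_{2j})\leq2.1\cdot2^{-p^*}\rho .
\]
Now let $(x_j,y_j,z_j)$ denote the coordinates of the first member of
$\pi_{2j}$, and define $q^*$ by $2^{-q^*}\leq\rho<2^{1-q^*}$. Then
$\kappa\leq p^*,q^*\leq w$, $|x_j-x_0|\leq2^{-p^*}$ and
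$|y_j-y_0|\leq2^{-q^*}$. Finally,
\[
 x_jy_0+z_j=\Phi(\pi_{2j})+\bar xy_0+(x_j-\bar x)(y_0-y_j),
\]
and the last term is at most $2^{-p^*-10}\rho$ in modulus. These elements
contradict Lemma~\ref{lem:ladder} at $(p^*,q^*)$.
\end{proof}

\subsection{Rings of hexagons}

There are $O(n^{18})$ instances of the inequalities \eqref{eq:F1},
\eqref{eq:F2}, \eqref{eq:F3}, \eqref{eq:F4} and \eqref{eq:F5}. Since $n$ is
large, some $\omega\in\Omega$ satisfies all of them. We fix such an $\omega$.
From now on $f$ is simply a non-negative function on hexagons with these five
properties, and we use nothing else about it.

Let $\cD=\B(a,r)\subseteq\B$, where $a$ is integral, and let $1\leq w\leq r$ be
integers. Put
\[
 m(\rho)=\max\{f(A):A\subseteq\cD\text{ is a hexagon},\ \diam A\leq\rho\}.
\]
We enlarge a hexagon $A\subseteq\cD$ in two stages. Let $A^*$ be the smallest
hexagon containing all integral $b\in\cD$ with
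$f(A\vee\{b\})\leq f(A)+200\Delta r/w$, and let
\[
 A^+=\{b\in\cD:\chi(b)\leq\chi(A^*)+2w\text{ for all roots }\chi\}.
\]
The hexagon $A^*$ is obtained from $A$ by adjoining at most six of these points
$b$, one for each root. Every vertex $b$ of $A^+$ is within distance $2w$ of an
integral point of $A^*$, because otherwise a root would separate $\B(b,2w)$ from
$A^*$. So twelve applications of \eqref{eq:F3} give
\begin{equation}\label{eq:cost}
 f(A^+)\leq f(A)+O\bigl(m(2w)+\Delta r/w\bigr).
\end{equation}

\begin{lemma}\label{lem:ring}
Let $3\leq l\leq5$, let $A_1,\dots,A_l\subseteq\cD$ be hexagons, and let
$b_i\in A_i\cap A_{i+1}$, with indices modulo $l$. Then the closed polygon
$b_1b_2\dots b_l$ has winding number zero about every point $P$ outside
$A_1^+\cup\dots\cup A_l^+$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:ring}]
Suppose that the winding number is not zero, so that $P\in\cD$. We enlarge the
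hexagons inside $\cD$ by a sequence of moves. Each move changes one hexagon. It
increases the value of $f$ on it by at most $2\Delta$, and it increases the
maximum of some root on it by $w$. There can be at most $60r/w$ such moves. So
it suffices to show that after at most $60r/w$ moves a further one is always
possible.

Let $A_i'\supseteq A_i$ be the current hexagons. By \eqref{eq:F2} we have
$A_i'\subseteq A_i^*$. Since $P\notin A_i^+$,
\[
 d_i=\max_\chi\bigl(\chi(P)-\chi(A_i')\bigr)>2w .
\]
Let $\chi_i$ attain this maximum. Regard the roots as Euclidean vectors, spaced
at angles of $60^\circ$. As $b$ runs along the side $b_{i-1}b_i\subseteq A_i'$,
the vector $P-b$ makes an acute angle with $\chi_i$. Hence $\chi_i$ and
$\chi_{i+1}$ are never opposite, and the signed angles from $\chi_i$ to
$\chi_{i+1}$ add up to $360^\circ$ times the winding number. As $l\leq5$, one of
these angles is $\pm120^\circ$.

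Write $A,B$ for the two hexagons concerned, $\chi,\psi$ for their roots, and
$b$ for their common vertex of the polygon. Then $\chi+\psi$ is a root. Let $o$
be the integral point with $\chi(o)=\chi(A)$ and $\psi(o)=\psi(B)$. We claim
that
\begin{equation}\label{eq:sides}
 [o,\langle0,2w\rangle]\subseteq A,\qquad[o,\langle2w,0\rangle]\subseteq B .
\end{equation}
By symmetry it is enough to check the six inequalities that define $A$ on the
first segment. The one for $\chi$ is clear. Those for $-\chi$, $-\psi$ and
$-\chi-\psi$ hold because $b\in A$, $\chi(b)\leq\chi(o)$ and
$\psi(b)\leq\psi(o)$. For the remaining two, the maximality of $\chi$ gives
\[
 (\chi+\psi)(A)\geq(\chi+\psi)(P)-\bigl(\chi(P)-\chi(A)\bigr)
 =\chi(o)+\psi(P)>\chi(o)+\psi(o)+2w ,
\]
and then $\psi(A)\geq(\chi+\psi)(A)-\chi(A)>\psi(o)+2w$. This proves
\eqref{eq:sides}.

By \eqref{eq:F5}, \eqref{eq:F3} and \eqref{eq:sides}, we can adjoin either
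$\langle w,w\rangle$ to $A$ or the same point to $B$ at a cost of at most
$\Delta+O(L)\leq2\Delta$. The point lies in $\cD$, since the value of each root
at it is between the values at $o$ and at $P$. Adjoining it increases $\chi(A)$,
respectively $\psi(B)$, by $w$. This is the required move.
\end{proof}

We shall use the following local-to-global theorem for systolic complexes, due
to Chepoi \cite{Chepoi} and to Januszkiewicz and \'Swi\k{a}tkowski \cite{JS}. In
this form it is contained in \cite[Theorem~3.1, (vii)$\Rightarrow$(ii)]{CO}. The
\emph{clique complex} of a graph has a simplex for each complete subgraph.

\begin{theorem}\label{thm:systolic}
Let $\Gamma$ be a finite connected graph with no induced cycle of length $4$ or
$5$, whose clique complex is simply connected. Call the distance from a fixed
vertex the level, and let $j\geq1$. Then:
\begin{enumerate}
\item[(i)] two adjacent vertices of level $j$ have a common neighbour of level
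$j-1$;
\item[(ii)] the neighbours of level $j-1$ of a vertex of level $j$ are pairwise
adjacent.
\end{enumerate}
\end{theorem}

The quadratic isoperimetric inequality is a well known consequence. We recall
the argument.

\begin{corollary}\label{cor:iso}
In such a graph, a closed walk of length $l$ is, as a $1$-chain, the sum of the
boundaries of at most $l^2$ oriented triangles.
\end{corollary}

\begin{proof}[Proof of Corollary~\ref{cor:iso}]
Measure levels from a vertex of the walk, and let $j\leq l/2$ be the highest
level reached. Suppose that $j\geq1$. Consider a maximal run $u_1,\dots,u_s$ of
vertices of level $j$, preceded by $u_0'$ and followed by $u_s'$. For
$1\leq i<s$, choose a common neighbour $u_i'$ of $u_i$ and $u_{i+1}$ of level
$j-1$. By (ii), $u_{i-1}'$ and $u_i'$ are equal or adjacent. Replace the run by
$u_1',\dots,u_{s-1}'$ and delete immediate repetitions. This uses fewer than $2s$
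triangles and does not lengthen the walk. So at most $2l$ triangles lower the
highest level by one.
\end{proof}

We can now compare a hexagon with much smaller ones. Fix a multiple $C_1$ of $8$
with $C_1\geq8/c_0$.

\begin{lemma}\label{lem:step}
Let $1\leq w\leq r_2\leq r_1\leq\rho$ be integers, let $r=C_1\rho$, and suppose
that $\cD=\B(a,r)\subseteq\B$. Then every hexagon $A\subseteq\B(a,\rho)$ satisfies
\[
 f(A)\ll m(r_1)+\Bigl(\frac{\rho}{r_1}\Bigr)^2m(2r_2)
 +\Bigl(\frac{\rho}{r_2}\Bigr)^6\Bigl(m(2w)+\frac{\Delta\rho}{w}\Bigr).
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:step}]
By \eqref{eq:F1} we may assume that $\rho\geq L$. Cut the boundary of $\cD$ into
$l\ll\rho/r_1$ segments of length at most $r_1$ with integral ends, and call them
\emph{outer seeds}. Cover $\cD$ by $O((\rho/r_2)^2)$ hexagons of the form
$\B(b,r_2)\cap\cD$, and call them \emph{inner seeds}. Let $N\ll(\rho/r_2)^2$ be
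the total number of seeds.

Apply the operation $B\mapsto B^+$ repeatedly to all seeds at once. At each stage
form the graph on the seeds in which two are adjacent if their current hexagons
meet. The graph can only gain edges, so one of the first $N^2$ steps leaves it
unchanged. Let $\Gamma$ be the graph at this step, and let $A_S$ and $A_S^+$ be
the hexagons of the seed $S$ before and after it. By \eqref{eq:cost},
\begin{equation}\label{eq:Theta}
 f(A_S^+)\leq f(S)+\Theta,\qquad\text{where}\quad
 \Theta\asymp(\rho/r_2)^4\bigl(m(2w)+\Delta\rho/w\bigr).
\end{equation}

\medskip\noindent\emph{The graph satisfies the hypotheses of
Theorem~\ref{thm:systolic}.}
The convex sets $A_S$ have union $\cD$. By the nerve theorem
\cite[Section~10]{Bjorner}, their nerve is homotopy equivalent to $\cD$, and so is
connected and simply connected. The clique complex of $\Gamma$ contains the nerve
and has the same edges. Hence it too is connected and simply connected.

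Suppose that $S_1,\dots,S_j$ is an induced cycle with $j\in\{4,5\}$. Only
consecutive sets $A_{S_i}^+$ meet, and the same is true of small open
neighbourhoods $U_i$ of them. Choose $b_i\in A_{S_i}\cap A_{S_{i+1}}$. By
Lemma~\ref{lem:ring}, the polygon $b_1\dots b_j$ has winding number zero about
every point outside $U=\bigcup U_i$. It is therefore homologous to zero in $U$.
On the other hand, $U_1\cap(U_2\cup\dots\cup U_j)$ is the disjoint union of
$U_1\cap U_2$ and $U_1\cap U_j$. The Mayer--Vietoris boundary map sends the polygon
to $\pm([b_1]-[b_j])\ne0$, a contradiction.

\medskip\noindent\emph{Few inner seeds are needed to cover $\cD$.}
Map $\Gamma$ to the plane as follows. Send each vertex $S$ to a point of $A_S$, and
each edge $SS'$ to a path of two segments through a point of $A_S\cap A_{S'}$. We can
do this so that the closed walk through the outer seeds runs once round the boundary
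of $\cD$. By Corollary~\ref{cor:iso}, this walk is the sum of at most $l^2$
triangles. Call a seed \emph{active} if it is outer or is a vertex of one of these
triangles. At most $3l^2$ inner seeds are active.

Suppose that an interior point $P$ of $\cD$ lies in no $A_S^+$ with $S$ active. The
image of each of our triangles is homotopic, within its three hexagons, to a polygon
as in Lemma~\ref{lem:ring}. So it has winding number zero about $P$. Then the
boundary of $\cD$ has winding number zero about $P$, which is absurd. Thus the
hexagons $A_S^+$ of the active seeds cover the interior of $\cD$.

\medskip\noindent\emph{The information in a segment.}
Let $J\subseteq\B(a,2\rho)$ be a segment of length $2\rho$ in a wall direction, with
integral ends. Put $\ell=r/4$. Suppose that an integral point $b\in J$ lies in
$A_S^+$ for an outer seed $S$. Then $A_S^+$ contains a parallelogram $[b,b']$ with
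$b'$ on the boundary of $\cD$. Its two sides at $b$ have total length
$|b-b'|\geq r/2$. Hence, for some wall direction $v$,
\[
 [b,b+\ell v]\subseteq A_S^+\qquad\text{and}\qquad
 f[b,b+\ell v]\leq m(r_1)+\Theta+O(L).
\]
For each of the six directions $v$, let $J_v$ be the segment between the first and
the last such point $b\in J$, if there are any. Since $L\leq2\rho\leq c_0\ell$, we
may apply \eqref{eq:F4} to its ends, and we get $f(J_v)\ll m(r_1)+\Theta$.

Every integral point of $J$ lies in some $J_v$, or in $J\cap A_S^+$ for an active
inner seed $S$. The gaps between these $O(l^2)$ segments have length one. By
\eqref{eq:F1}--\eqref{eq:F3} and \eqref{eq:Theta},
\[
 f(J)\ll m(r_1)+l^2\bigl(m(2r_2)+\Theta\bigr).
\]
Finally, $A$ lies in the parallelogram of those $b$ with $|\chi_{12}(b-a)|\leq\rho$
and $|\chi_{23}(b-a)|\leq\rho$. This parallelogram is $J\vee J'$, where $J$ and $J'$
are its two sides at an obtuse vertex. The lemma follows from \eqref{eq:F2} and
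\eqref{eq:F3}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:count}}

For $j\geq0$, let $m_j$ be the maximum of $f(A)$ over the hexagons $A$ of diameter
at most $2^j$ whose $C_12^{j+1}$-neighbourhood lies in $\B$. Put $m_j=0$ if there are
none. Take such an $A$, an integral point $a\in A$, and $\rho=2^j$. For $i<j$, every
hexagon in $\B(a,C_1\rho)$ of diameter at most $2^i$ is admitted in the definition of
$m_i$. Let $1\leq i_1\leq i_2\leq i_3<j$. Lemma~\ref{lem:step}, with
$r_1=2^{j-i_1}$, $2r_2=2^{j-i_2}$ and $2w=2^{j-i_3}$, gives
\begin{equation}\label{eq:recursion}
 m_j\leq2^{C_2-2}\bigl(m_{j-i_1}+2^{2i_1}m_{j-i_2}+2^{6i_2}m_{j-i_3}
 +2^{7i_3}\Delta\bigr)
\end{equation}
for some absolute positive integer $C_2$.

Let $u=\lceil(\log n)^{1/4}\rceil$ and choose
\[
 i_1=uC_2,\qquad i_2=u(C_2+2i_1),\qquad i_3=u(C_2+6i_2)\ll u^3 .
\]
We claim that, for a large absolute constant $C_3\geq2^{C_2}$,
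\begin{equation}\label{eq:final}
 m_j\leq C_3\,2^{7i_3+j/u}\Delta\qquad(j\geq0).
\end{equation}
For $j\leq i_3$ this follows from \eqref{eq:F1}. For $j>i_3$ it follows by induction,
since each of the four terms in \eqref{eq:recursion} contributes at most a quarter of
the right-hand side of \eqref{eq:final}.

Take $c=1/(8C_1+1)$, and choose $j$ with $2cn\leq2^j<4cn$. The hexagon
$[a_*,b_*]\subseteq\B(0,cn)$ is admitted in the definition of $m_j$. Both $i_3$ and
$j/u$ are $O((\log n)^{3/4})$. So \eqref{eq:goal} and \eqref{eq:final} give
\[
 \log\cN_K(\B;a_*,b_*)\leq m_j\ll K^{48}\bigl(\log(Kn)\bigr)^4\,2^{O((\log n)^{3/4})}.
\]
This proves Theorem~\ref{thm:count}, and with it Theorem~\ref{thm:main}. \qed

\section{Applications to Continued Fractions and Cubic Fields}

In this section $C$ denotes a suitable absolute constant.

\subsection{The partial quotients of a counterexample}

For irrational $\alpha$, let $P_\alpha(m)$ be the number of different blocks of $m$
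consecutive partial quotients of $\alpha-\lfloor\alpha\rfloor$.

\begin{corollary}\label{cor:words}
If $(\alpha,\beta)\in E$, then
$\log P_\alpha(m)\ll_{\alpha,\beta}\exp\bigl(C(\log m)^{3/4}\bigr)$ for all $m\geq2$.
\end{corollary}

\begin{proof}[Proof of Corollary~\ref{cor:words}]
We may assume that $\alpha,\beta\in(0,1)$. For some $K$, the matrix
$g=g_{\alpha,\beta}$ of \eqref{eq:g} is $K$-bounded on every $\cT_n$. Let $c_j$ be the
partial quotients of $\alpha$ and $p_j/q_j$ its convergents. The $c_j$ are bounded,
since $\alpha$ is badly approximable. Let $r_j$ be the nearest integer to $q_j\beta$,
and for $j\geq0$ put $s_j=\lfloor\log_2q_j\rfloor$ and
\[
 \gamma_j=\begin{pmatrix}q_j&q_{j-1}&0\\p_j&p_{j-1}&0\\r_j&r_{j-1}&\pm1\end{pmatrix}
 \in\SL_3(\Z).
\]
The entries of $D(a(s_j,0))g\gamma_j$ are bounded by $2$. After increasing $K$, the
matrix $\gamma_j$ is therefore reduced for $g$ at $a(s_j,0)$. The upper left block of
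$\gamma_j^{-1}\gamma_{j+m}$ is
\[
 \begin{pmatrix}c_{j+1}&1\\1&0\end{pmatrix}\cdots
 \begin{pmatrix}c_{j+m}&1\\1&0\end{pmatrix},
\]
and it determines the block $c_{j+1},\dots,c_{j+m}$. There is $n\ll_\alpha m$ such that
$s_{j+m}-s_j\leq n$ for all $j$, and each $D(a(s_j,0))g$ is $K$-bounded on $\cT_n$.
Hence $P_\alpha(m)\leq\sum_{s=0}^n\cN_K(\cT_n;0,a(s,0))$, and
Corollary~\ref{cor:triangle} applies.
\end{proof}

\subsection{Minkowski's bound}

By Minkowski's theorem, every ideal class of a cubic field of discriminant $d>0$
contains an integral ideal of norm $O(\sqrt d)$. Call the field \emph{$\eps$-bad} if
some class contains no integral ideal of norm less than $\eps\sqrt d$.

\begin{corollary}\label{cor:fields}
For $0<\eps\leq1/2$ and $X\geq16$, the number of $\eps$-bad totally real cubic fields
of discriminant at most $X$ is at most
\[
 \exp\Bigl(\eps^{-C}\exp\bigl(C(\log\log X)^{3/4}\bigr)\Bigr).
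\]
\end{corollary}

\begin{proof}[Proof of Corollary~\ref{cor:fields}]
As in \cite{ELMV}, we use the fact that the orbits of different fields are well
separated. An $\eps$-bad field has an ideal $\mathfrak b$ with
$|\mathrm N(\xi)|\geq\eps\sqrt d\,\mathrm N(\mathfrak b)$ for all non-zero
$\xi\in\mathfrak b$. Embed $\mathfrak b$ in $\R^3$ and rescale it to a lattice $g\Z^3$
with $g\in\SL_3(\R)$. Let $F_g(\zeta)$ be the product of the coordinates of $g\zeta$.
Then $|F_g|\geq\eps$ on $\Z^3\setminus\{0\}$, so $g$ is $K$-bounded on all of $\fa$ with
$K=\eps^{-O(1)}$. We choose $g$ so that the identity is reduced at $0$. The cubic form
$\sqrt d\,F_g$ takes integer values on $\Z^3$, so $6\sqrt d\,F_g$ has integer
coefficients.

Let $\rho$ be a large absolute multiple of $\lceil\log(KX)\rceil$, and choose reduced
matrices for $g$ at the six vertices of $\B(0,\rho)$. By Theorem~\ref{thm:count} with
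$n=\lceil\rho/c\rceil$, the number of possible sextuples satisfies the stated bound.
Suppose that $g$ and $g'$, coming from fields of discriminants $d,d'\leq X$, have the
same sextuple. Then the off-diagonal entries of $g'g^{-1}$ are bounded by
$K^22^{-\rho}$. As this matrix has determinant one and norm at most $K^2$, the
coefficients of $F_{g'}-F_g$ are bounded by $K^{O(1)}2^{-\rho}$. The $2\times2$ minors
formed from the coefficients of $6\sqrt d\,F_g$ and $6\sqrt{d'}\,F_{g'}$ are therefore
integers of modulus at most $XK^{O(1)}2^{-\rho}<1$. So the two forms are proportional.
The ratios of the coefficients of any linear factor of $F_g$ generate a copy of the
field, and hence the two fields are isomorphic.
\end{proof}

\end{document}
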